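\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\oF}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\Bm}{\mathbf{B}_-}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newenvironment{proof}{\noindent {\bf Proof}\ }{\mbox{}\hfill$\Box$\medskip}

\begin{document}
\title{Line bundles without weak Zariski decomposition in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{bi} Birkar introduced weak Zariski decompositions. A divisor has one if, on some birational model, it is numerically the sum of a nef and an effective divisor. Assuming the minimal model program in lower dimensions, he showed that a log canonical pair has a minimal model exactly when its log canonical divisor has such a decomposition. The condition is very mild. It holds for all big divisors, so the examples of Cutkosky \cite{cu} and Nakayama \cite{na} against the stronger forms of Zariski decomposition do not affect it. It also holds for all pseudoeffective divisors on surfaces. The question arises whether every pseudoeffective divisor has a weak Zariski decomposition.

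For real coefficients Lesieutre \cite{le} has shown that the answer is no. On the blow-up of $\PP^3$ in nine very general points he found a pseudoeffective $\R$-divisor which is negative on a Zariski dense set of curves. His divisor is an eigenvector of a Cremona action for an irrational eigenvalue, and he works over an uncountable field. The example in \cite{le2} for the relative situation is an $\R$-divisor as well. This leaves open the question for line bundles, and the question over finite fields, where no points are very general.

In the present paper we answer both questions negatively in every characteristic $p>0$. Let $k$ be algebraically closed of characteristic $p$. If $k \neq \oF_p$, we construct a smooth projective rational threefold over $k$ with a pseudoeffective \emph{line bundle} which is negative on a Zariski dense set of curves. Such a line bundle has no weak Zariski decomposition, and its diminished base locus is dense but not closed. Three is the smallest dimension in which this can happen. A variant of the construction gives an $\R$-divisor with the same properties on a rational threefold for every $k$, including $k=\oF_p$.

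Our threefolds are families of rational surfaces over a line. As in \cite{le}, the divisor comes from an eigenvector, and the negative curves arise by transporting a single $(-2)$-curve along a sequence of transformations. A Cremona transformation acts on the Picard lattice by an automorphism, so it cannot expand a rational class. We therefore combine a Cremona transformation from the list of Adler, Bobenko and Suris \cite{abs} with the partial Frobenius maps $(x,y)\mapsto (x^p,y)$ and $(x,y)\mapsto(x,y^p)$. The composite has an integral eigenvector with eigenvalue $p^2$. It is modelled on the partial Frobenius maps of Drinfeld \cite{dr}, whose theory we do not need.

It is known that in characteristic $p$ a line bundle may be nef on the generic fibre of a family and fail to be nef on infinitely many closed fibres. This follows from the work of Monsky \cite{mo}, Brenner and Trivedi, see \cite{la}, section 5. For our purpose the line bundle must in addition become pseudoeffective on the total space after adding finitely many fibres, and this is the main point of the proof. Heuristically, the $j$-th transformation costs a number of fibres equal to the height of its coefficients divided by the $j$-th power of the eigenvalue. So we have to choose the family and the transformations in such a way that these heights grow more slowly than the powers of the eigenvalue. The precise argument is a telescoping estimate as in the theory of canonical heights \cite{cs}.

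In the final section we pass from the $\R$-divisor to a line bundle on a variety of dimension six, using a projective bundle and an abelian surface in the manner of \cite{cu} and \cite{na}. Thus pseudoeffective line bundles without weak Zariski decomposition exist over every algebraically closed field of positive characteristic. We do not know whether there is one on a threefold over $\oF_p$, and our method gives nothing in characteristic zero.

\section{Rational surfaces and partial Frobenius maps}

Let $K$ be a field of characteristic $p>0$. For $\alpha,\beta \in K\setminus\{0,1\}$ we set
\[
(a_0,a_1,a_2,a_3)=(0,1,\infty,\alpha), \qquad (b_0,b_1,b_2,b_3)=(0,1,\infty,\beta).
\]
On $\PP^1\times\PP^1$, with coordinates $x,y$, consider the vertical lines $A_i=\{x=a_i\}$ and the horizontal lines $B_j=\{y=b_j\}$. Put $\sigma_0=\id$, $\sigma_1=(0\,2)(1\,3)$ and $\sigma_2=(0\,3)(1\,2)$. The four points $(a_i,b_{\sigma_v(i)})$ are called the points of type $v$. Altogether these are twelve distinct points. Note that the involutions
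\[
\mu_0^\beta(y)=y, \qquad \mu_1^\beta(y)=\frac{\beta}{y}, \qquad \mu_2^\beta(y)=\frac{y-\beta}{y-1}
\]
satisfy $\mu_v^\beta(b_j)=b_{\sigma_v(j)}$. At each of the twelve points we write $s$ and $r$ for local equations of the vertical and of the horizontal line through it.

\begin{defn}\label{t1}
i) $S(\alpha,\beta)$ is the blow-up of $\PP^1\times\PP^1$ in the ideals $(s,r)$ at the points of types $0$ and $1$ and in the ideals $(s^p,r)$ at the points of type $2$.

ii) $S'(\alpha,\beta)$ is the blow-up of $\PP^1\times\PP^1$ in the ideals $(s,r^p)$ at the points of types $0$ and $1$ and in the ideals $(s,r)$ at the points of type $2$.
\end{defn}

These are normal projective surfaces, whose singularities are of type $A_{p-1}$. Let $E_v$, respectively $E_v'$, be the effective Cartier divisor cut out by the four ideals of type $v$. By $H_1$ and $H_2$ we denote the pullbacks of the classes of a vertical and of a horizontal line. On $S(\alpha,\beta)$ we have
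\[
H_1H_2=1, \qquad E_0^2=E_1^2=-4, \qquad E_2^2=-4p,
\]
and all other products among these five classes vanish. Let $V$ be the real vector space with basis $H_1,H_2,E_0,E_1,E_2$. We use the same space $V$ for all $\alpha$ and $\beta$. It contains the classes
\[
\delta_0=H_1+H_2-E_0, \qquad \delta_1=H_1+H_2-E_1, \qquad \varepsilon=pH_1+H_2-E_2,
\]
which satisfy
\begin{equation}\label{eq:1}
\delta_0^2=\delta_1^2=-2, \qquad \varepsilon^2=-2p, \qquad \delta_0\delta_1=2, \qquad \delta_0\varepsilon=\delta_1\varepsilon=p+1.
\end{equation}
On $S'(\alpha,\beta)$ we set $\delta_2'=H_1+H_2-E_2'$, a class of square $-2$. For a class $\gamma$ with $\gamma^2\neq 0$ let $\rho_\gamma(c)=c-2(c\gamma)\gamma/\gamma^2$ be the reflection in $\gamma$.

\begin{lemma}\label{t2}
Assume that $\alpha\neq\beta$. Then there are isomorphisms
\[
R_0,R_1: S(\alpha,\beta)\longrightarrow S(\beta,\alpha), \qquad R_2: S'(\alpha,\beta)\longrightarrow S'(\beta,\alpha)
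\]
whose pullbacks act on the five basic classes by $\rho_{\delta_0}$, $\rho_{\delta_1}$ and $\rho_{\delta_2'}$, respectively. In the coordinates $x,y$ they are given by fixed rational functions of $x,y,\alpha,\beta$.
\end{lemma}

\begin{proof}
We use the map $F_{\mathrm I}$ of \cite{abs}, with its two components interchanged. Put
\[
\ell_0=(1-\beta)x+(\alpha-1)y+\beta-\alpha, \qquad \ell_2=\beta(1-\alpha)x+(\alpha-\beta)xy+\alpha(\beta-1)y
\]
and
\[
R(x,y)=(x',y')=\Big(\beta x\,\frac{\ell_0}{\ell_2},\ \alpha y\,\frac{\ell_0}{\ell_2}\Big).
\]
Let $Y$ be the blow-up of $\PP^1\times\PP^1$ in the four points $(a_i,b_i)$ only, with exceptional curves $e_i$ and $e=\sum e_i$. Strict transforms on $Y$ keep their names. Let $\Gamma_i$ be the graph of the M\"obius transformation which sends $a_j$ to $b_j$ for all $j\neq i$. Since $\alpha\neq\beta$, it does not pass through $(a_i,b_i)$. Hence its class on $Y$ is $H_1+H_2-e+e_i$, and the $\Gamma_i$ are four disjoint $(-1)$-curves.

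By substitution one checks that $\ell_0$ and $\ell_2$, viewed as forms of bidegree $(1,1)$, define $\Gamma_0$ and $\Gamma_2$. Therefore the divisor of $x'$ on $Y$ is $(A_0+\Gamma_0)-(A_2+\Gamma_2)$. Its two parts are disjoint, so $x'$ is a morphism $Y\to\PP^1$ with fibre class $2H_1+H_2-e$. The curves $A_i$ and $\Gamma_i$ have degree zero with respect to this class, and they meet. Thus $x'$ is constant on $A_i\cup \Gamma_i$. In the same way $y'$ is a morphism with fibre class $H_1+2H_2-e$ which is constant on $B_i\cup \Gamma_i$.

The function $\ell_0/\ell_2$ equals $1/\beta$ on the lines $x=1$ and $y=\beta$, and it equals $1/\alpha$ on the lines $x=\alpha$ and $y=1$. It follows that for all $i$ we have
\[
x'=b_i \ \mbox{ on } A_i\cup \Gamma_i \qquad \mbox{and} \qquad y'=a_i \ \mbox{ on } B_i\cup \Gamma_i .
\]
The two fibre classes have intersection number one. Hence $R:Y\to\PP^1\times\PP^1$ is a birational morphism, and it contracts $\Gamma_i$ to $(b_i,a_i)$. As $Y$ has Picard number six, $R$ identifies $Y$ with the blow-up in these four points. It maps the $i$-th vertical line to the $i$-th vertical line, and likewise for the horizontal lines. With $\gamma=H_1+H_2-e$, the pullbacks of $H_1$, $H_2$ and $e$ are $H_1+\gamma$, $H_2+\gamma$ and $\sum \Gamma_i=e+4\gamma$. So $R^*$ acts on these classes by $\rho_\gamma$.

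Now set $R_v=(\id\times\mu_v^\alpha)\circ R\circ(\id\times\mu_v^\beta)$. This is an isomorphism between the blow-ups in the points of type $v$, and it again preserves the numbering of the eight lines. The points of the other two types are intersection points of these lines, and the ideals in definition \ref{t1} are defined in terms of the lines. Hence $R_v$ respects these ideals. It therefore lifts to an isomorphism as claimed, whose pullback fixes the exceptional classes of the other two types.
\end{proof}

\begin{lemma}\label{t3}
The maps $\Phi(x,y)=(x^p,y)$ and $\Psi(x,y)=(x,y^p)$ define finite universal homeomorphisms of degree $p$
\[
\Phi:S(\alpha,\beta)\longrightarrow S'(\alpha^p,\beta), \qquad \Psi:S'(\alpha,\beta)\longrightarrow S(\alpha,\beta^p).
\]
We have $\Phi^*\Psi^*=p\cdot\id$ on $V$ and $\Phi^*\delta_2'=\varepsilon$.
\end{lemma}

\begin{proof}
The map $\Phi$ pulls back the ideal $(s,r^p)$ to $(s^p,r^p)$ and the ideal $(s,r)$ to $(s^p,r)$. On the blow-up of $(s,r)$ the ideal $(s^p,r^p)$ becomes invertible, with $p$ times the exceptional curve as its divisor. By the universal property of blow-ups $\Phi$ is a morphism, and $\Phi^*$ maps $H_1,H_2,E_0',E_1',E_2'$ to $pH_1,H_2,pE_0,pE_1,E_2$. In the same way $\Psi$ is a morphism, and $\Psi^*$ maps $H_1,H_2,E_0,E_1,E_2$ to $H_1,pH_2,E_0',E_1',pE_2'$. This gives the two formulas.

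The composites $\Psi\circ\Phi$ and $\Phi\circ\Psi$ are relative Frobenius morphisms. Hence $\Phi$ and $\Psi$ are universally injective. Being proper and dominant, they are finite universal homeomorphisms.
\end{proof}

\begin{construction}\label{t4}
\rm
We distinguish two cases for the rest of the paper:
\[
\begin{array}{llll}
\mbox{case I:} & T=R_0, & \delta=\delta_0, & \kappa=p+1,\\[2pt]
\mbox{case II:} & T=R_0\circ R_1\circ R_0, & \delta=\delta_1+2\delta_0, & \kappa=3(p+1).
\end{array}
\]
Since $\rho_{\delta_0}(\delta_1)=\delta_1+2\delta_0$, we have $T^*=\rho_\delta$ in both cases. By \eqref{eq:1} we also have $\delta^2=-2$, $\delta\delta_0=-2$ and $\delta\varepsilon=\kappa$. If $\alpha\neq\beta$ and $\alpha\neq\beta^p$, we define $G$ as the composite
\[
S(\alpha,\beta)\xrightarrow{T}S(\beta,\alpha)\xrightarrow{\Phi}S'(\beta^p,\alpha)\xrightarrow{R_2}S'(\alpha,\beta^p)\xrightarrow{\Psi}S(\alpha,\beta^{p^2}).
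\]
It is a finite universal homeomorphism.
\end{construction}

Let $u>u'$ be the roots of $z^2-\kappa z+p$. In case I we have $u=p$ and $u'=1$. In case II the polynomial is negative at $z=1$, so that $0<u'<1$ and $u>p$. We put
\[
L=u\delta+\varepsilon, \qquad M=u'\delta+\varepsilon .
\]
In case I the class $L=2pH_1+(p+1)H_2-pE_0-E_2$ is integral.

\begin{prop}\label{t5}
i) We have $G^*=p\,\rho_\delta\rho_\varepsilon$ on $V$. Moreover $G^*L=u^2L$ and $G^*M=u'^2M$.

ii) We have $L^2=0$, $L\delta<0$, $L\delta_0<0$ and $M\delta_0>0$.

iii) The classes $c_n=(G^*)^nH_1$ satisfy $\lim_{n\to\infty}u^{-2n}c_n=aL$ for some $a>0$.
\end{prop}

\begin{proof}
i) For $c\in V$, lemma \ref{t3} gives $\Psi^*c\cdot\delta_2'=p^{-1}(\Phi^*\Psi^*c\cdot\Phi^*\delta_2')=c\varepsilon$. Hence
\[
\Phi^*R_2^*\Psi^*c=pc+(c\varepsilon)\varepsilon=p\,\rho_\varepsilon(c),
\]
which proves the first formula. Explicitly we get
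\[
G^*\delta=(\kappa^2-p)\delta+\kappa\varepsilon, \qquad G^*\varepsilon=-p\kappa\delta-p\varepsilon .
\]
If $z^2=\kappa z-p$, it follows that $G^*(z\delta+\varepsilon)=(\kappa z^2-pz)\delta+z^2\varepsilon=z^2(z\delta+\varepsilon)$.

ii) We compute $L^2=-2(u^2-\kappa u+p)=0$ and $L\delta=\kappa-2u=u'-u$. Further $L\delta_0=p+1-2u$ and $M\delta_0=p+1-2u'$. Now use $u\ge p$ and $u'\le 1$.

iii) We have $M^2=0$ and $LM=\kappa^2-4p>0$. Hence $V$ is the direct sum of $\R L$, $\R M$ and their orthogonal complement, on which $G^*$ acts by $p$. Both $p$ and $u'^2$ are smaller than $u^2$. So the limit exists, with $a=(H_1M)/(LM)$. This number is positive since $H_1\delta>0$ and $H_1\varepsilon>0$.
\end{proof}

\section{Pseudoeffective divisors on threefolds}

From now on $k$ is an algebraically closed field of characteristic $p$. Let $Z$ be a smooth projective variety over $k$ and let $D$ be an $\R$-divisor on $Z$. A \emph{weak Zariski decomposition} of $D$ consists of a projective birational morphism $g:Z'\to Z$ from a normal variety and a numerical equivalence $g^*D\equiv P+N$, where $P$ is a nef and $N$ an effective $\R$-Cartier divisor.

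The \emph{diminished base locus} $\Bm(D)$ is the union of the stable base loci $\Bs(D+A)$, taken over all ample $\R$-divisors $A$ for which $D+A$ is a $\Q$-divisor, see \cite{elmnp}. We regard it as a subset of the scheme $Z$. It contains every curve $C$ with $DC<0$. If $D$ is pseudoeffective, it does not contain the generic point of $Z$.

\begin{construction}\label{t6}
\rm
We let $\alpha$ and $\beta$ depend on a coordinate $t$ on $\PP^1_k$. In case I we assume that $k\neq\oF_p$, choose $\tau\in k$ transcendental over $\F_p$ and set
\[
\alpha=t, \qquad \beta=\tau .
\]
In case II the field $k$ is arbitrary, and we set
\[
\alpha=t+1, \qquad \beta=t .
\]
In the product of the $x$-line and the $t$-line, blow up the points where the graph of $\alpha$ meets one of the sections $x=0,1,\infty$. These intersections are transversal. We obtain a smooth surface $Z_\alpha\to\PP^1$ with four disjoint sections and at worst nodal fibres. Define $Z_\beta$ in the same way, using the $y$-line.

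The threefold $Z_\alpha\times_{\PP^1}Z_\beta$ is smooth except at pairs of nodes, where it has ordinary double points. Blowing these up gives a smooth projective threefold $W$. The sections give divisors $\mathcal A_i$ and $\mathcal B_j$ on $W$. The curves $\mathcal A_i\cap\mathcal B_j$ are disjoint sections of $W\to\PP^1$. Along each of them the equations $s,r$ of the two divisors are relative coordinates.

Now blow up the eight curves of types $0$ and $1$. Over each curve of type $2$ blow up $p$ times: first the curve itself, and then each time the intersection of the newest exceptional divisor with the strict transform of $\mathcal B_j$. This makes the ideal $(s^p,r)$ invertible. The result is a smooth projective rational threefold
\[
\pi:X\longrightarrow\PP^1
\]
with a birational morphism to $\PP^1\times\PP^1\times\PP^1$. Let $F$ be the class of a fibre of $\pi$. Let $\mathcal E_v$ be the effective divisor on $X$ cut out by the ideals of type $v$ from definition \ref{t1}, i). All its components dominate $\PP^1$. For $c=dH_1+eH_2-\sum m_vE_v$ in $V$ we put
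\[
D(c)=dH_1+eH_2-\sum m_v\mathcal E_v ,
\]
where $H_1$ and $H_2$ are pulled back from the $x$-line and the $y$-line. Let $U\subset\PP^1$ be the open set where $\alpha,\beta\neq0,1,\infty$. For every point $t$ of $U$, including the generic point, the fibre $X_t$ maps birationally onto $S(\alpha(t),\beta(t))$. The restriction of $D(c)$ to $X_t$ is the pullback of $c$.
\end{construction}

\begin{theorem}\label{t7}
Let $m$ be a sufficiently large integer and set $D=D(L)+mF$. In case I this is an integral divisor class. In both cases the following assertions hold.

i) $D$ is pseudoeffective.

ii) There are irreducible curves $C_1,C_2,\ldots$ on $X$ with $DC_n<0$ for all $n$, whose union is Zariski dense.
\end{theorem}

\begin{proof}
i) Let $K=k(t)$. For a non-zero bihomogeneous form $f$ on $\PP^1_K\times\PP^1_K$ we define the height $h(f)$ as follows. Rescale $f$ so that its coefficients are coprime polynomials in $t$, and take their maximal degree. By Gauss' lemma we have $h(f_1f_2)=h(f_1)+h(f_2)$.

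By lemma \ref{t8} proven below, there is a constant $C$ with the following property. Write $c_n=dH_1+eH_2-\sum m_vE_v$. Then there is a form $f$ of bidegree $(d,e)$ with $h(f)\le Cu^{2n}$ such that $\mathrm{div}(f)-\sum m_vE_v$ is effective on the surface $S(\alpha,\beta)$ over $K$.

After rescaling, $f$ defines a divisor of tridegree $(d,e,h(f))$ on $\PP^1\times\PP^1\times\PP^1$. Pull it back to $X$ and subtract $\sum m_v\mathcal E_v$. The result is effective on the generic fibre of $\pi$, and we have subtracted no component of a closed fibre. Hence it is effective. Its class is $D(c_n)+h(f)F$. Therefore $D(c_n)+Cu^{2n}F$ is pseudoeffective for all $n$. Dividing by $au^{2n}$ and using proposition \ref{t5}, iii), we find that $D(L)+(C/a)F$ is pseudoeffective. So any $m\ge C/a$ will do.

ii) For every $n\ge1$ we first choose a closed point $t_n\in U$ at which
\begin{equation}\label{eq:2}
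\alpha=\beta^{p^{2n}} \qquad\mbox{and}\qquad \alpha\neq\beta^{p^i} \ \mbox{ for } 0\le i<2n .
\end{equation}
In case I take $t_n=\tau^{p^{2n}}$. In case II the equation $t+1=t^{p^i}$ has no solution for $i=0$. For $i\ge1$ it has exactly $p^i$ solutions, none of which is $0$, $1$ or $-1$. Since $p^{2n}>p+p^2+\ldots+p^{2n-1}$, a point $t_n$ as required exists. By \eqref{eq:2} the points $t_n$ are pairwise different.

Condition \eqref{eq:2} allows us to apply construction \ref{t4} $n$ times at the point $t_n$. We obtain a finite homeomorphism
\[
G^{(n)}:S(\alpha(t_n),\beta(t_n))\longrightarrow S(\alpha(t_n),\alpha(t_n)).
\]
On the target, the diagonal $x=y$ passes through the four points of type $0$ and through none of the other eight. Its strict transform $\Delta$ is thus an irreducible Cartier divisor of class $\delta_0$. As $G^{(n)}$ is a homeomorphism, the pullback of $\Delta$ is a positive multiple $\nu_n$ of an irreducible curve. Let $C_n\subset X_{t_n}$ be the strict transform of this curve. For $c\in V$ we have
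\[
D(c)\cdot C_n=\nu_n^{-1}\;c\cdot(G^*)^n\delta_0 .
\]
The map $G^*$ multiplies the intersection form by $p^2=u^2u'^2$. Using $FC_n=0$ and proposition \ref{t5}, we get
\begin{equation}\label{eq:3}
D\cdot C_n=\nu_n^{-1}u'^{\,2n}(L\delta_0)<0, \qquad D(M)\cdot C_n=\nu_n^{-1}u^{2n}(M\delta_0)>0 .
\end{equation}
The ratio of these two numbers takes a different value for each $n$. Hence the numerical classes of the $C_n$ are pairwise different.

Assume that the union of the $C_n$ is not dense. Then some irreducible component $\Sigma$ of its closure contains infinitely many of them. These curves lie in different fibres of $\pi$. So $\Sigma$ is a surface dominating $\PP^1$, and they are components of fibres of $\Sigma\to\PP^1$. In particular they have bounded degree with respect to an ample divisor on $X$. But curves of bounded degree lie in finitely many numerical classes, a contradiction.
\end{proof}

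\begin{lemma}\label{t8}
Let $K=k(t)$, with $\alpha,\beta\in K$ as in construction \ref{t6}. There is a constant $C$ such that for all $n$ the following holds. The class $c_n=dH_1+eH_2-\sum m_vE_v$ is nef on $S(\alpha,\beta)$, and there is a form $f\neq 0$ of bidegree $(d,e)$ with $h(f)\le Cu^{2n}$ for which $\mathrm{div}(f)-\sum m_vE_v$ is effective. Moreover $L$ is nef on $S(\alpha,\beta)$.
\end{lemma}

\begin{proof}
Put $\beta_j=\beta^{p^{2j}}$ and $S_j=S(\alpha,\beta_j)$. In $K$ we have $\alpha\neq\beta^{p^i}$ for all $i\ge0$. Hence construction \ref{t4} gives morphisms $G_j:S_j\to S_{j+1}$ for all $j\ge0$.

Each $G_j$ is obtained from the same explicit formulas by inserting $\alpha$ and $\beta_j$. It can therefore be written as
\[
G_j=\big((x_0:x_1),(y_0:y_1)\big),
\]
where $x_0,x_1,y_0,y_1$ are bihomogeneous forms whose coefficients are polynomials in $\alpha$ and $\beta_j$ of degree bounded independently of $j$. We allow common factors. These coefficients are polynomials in $t$ of degree at most $C'\theta^j$, where $C'$ does not depend on $j$ and
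\[
\theta=1 \ \mbox{ in case I}, \qquad \theta=p^2 \ \mbox{ in case II}.
\]
In both cases we have
\begin{equation}\label{eq:4}
\theta<u^2 .
\end{equation}

Fix $n$. Let $D_n$ be the pullback to $S_n$ of the line $x=0$, and put $D_j=G_j^*D_{j+1}$ for $j<n$. Then $D_j$ is an effective Cartier divisor on $S_j$ of class
\[
c_{n-j}=d_jH_1+e_jH_2-\sum_v m_{j,v}E_v .
\]
This class is nef, being a pullback of $H_1$. For $j=0$ this is the first assertion, and the last one follows by proposition \ref{t5}, iii). Intersecting with $E_v$ shows that $m_{j,v}\ge0$. The effective divisor $D_j+\sum m_{j,v}E_v$ has class $d_jH_1+e_jH_2$. Hence it is the divisor of a form $f_j$ of bidegree $(d_j,e_j)$. By proposition \ref{t5}, iii) we have $d_j+e_j\le C''u^{2(n-j)}$, with $C''$ independent of $n$ and $j$.

Since $D_{j+1}\le\mathrm{div}(f_{j+1})$, we have $D_j\le G_j^*\,\mathrm{div}(f_{j+1})$. Compare multiplicities at the generic points of curves in $\PP^1\times\PP^1$. It follows that $f_j$ divides the non-zero form $f_{j+1}(x_0,x_1,y_0,y_1)$. Heights are additive and non-negative, so that
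\[
h(f_j)\le h(f_{j+1})+(d_{j+1}+e_{j+1})\,C'\theta^j .
\]
We have $h(f_n)=0$. Summing over $j$ gives
\[
h(f_0)\le C'C''\,u^{2n-2}\sum_{j\ge0}(\theta/u^2)^j ,
\]
and the series converges by \eqref{eq:4}. Thus $f=f_0$ has the required properties.
\end{proof}

The passage from negative curves to decompositions is standard, c.f.\ \cite{le}. We state it in a form which also serves in the next section.

\begin{lemma}\label{t9}
Let $D$ be a pseudoeffective $\R$-divisor on a smooth projective variety $Z$, and assume that $\Bm(D)$ is Zariski dense. Then $\Bm(D)$ is not closed, and $D$ has no weak Zariski decomposition.
\end{lemma}

\begin{proof}
The first claim holds because $\Bm(D)$ misses the generic point. Assume that $g^*D\equiv P+N$ is a weak Zariski decomposition. Fix an ample divisor $A_0$ on $Z$. Since $g^*A_0$ is big, we may write $g^*A_0\sim_\Q A'+N'$ with $A'$ ample and $N'$ effective.

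Let $A$ be ample with $D+A$ a $\Q$-divisor, and choose $\eta>0$ such that $A-\eta A_0$ is still ample. Then
\[
g^*(D+A)-(N+\eta N')\equiv P+\eta A'+g^*(A-\eta A_0)
\]
is ample. This remains true if we replace $N+\eta N'$ by a nearby effective $\Q$-Cartier divisor with the same support. Hence $\Bs(D+A)$ lies in the union of $g(\mathrm{Supp}\,(N+N'))$ and the locus over which $g$ is not an isomorphism. This proper closed subset does not depend on $A$, which contradicts the density of $\Bm(D)$.
\end{proof}

Combining theorem \ref{t7} and lemma \ref{t9} we obtain:

\begin{cor}\label{t10}
Let $k$ be an algebraically closed field of characteristic $p>0$.

i) If $k\neq\oF_p$, there is a smooth projective rational threefold over $k$ with a pseudoeffective line bundle which has no weak Zariski decomposition. Its diminished base locus is dense and not closed.

ii) For every $k$, including $k=\oF_p$, there is a smooth projective rational threefold over $k$ with a pseudoeffective $\R$-divisor having the same properties.
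\end{cor}

\section{Line bundles over finite fields}

In case II the number $u$ is irrational, since $u'$ is an algebraic integer between $0$ and $1$. We now place $D$ on a segment with integral endpoints which meets the pseudoeffective cone in just one point. This turns it into a line bundle, at the price of three more dimensions.

\begin{theorem}\label{t11}
Over every algebraically closed field $k$ of positive characteristic, in particular over $\oF_p$, there is a smooth projective variety of dimension six with a pseudoeffective line bundle which has no weak Zariski decomposition. Its diminished base locus is dense and not closed.
\end{theorem}

\begin{proof}
Let $X$, $m$, $D$ and $C_n$ be as in case II of theorem \ref{t7}. Let $J$ be an elliptic curve over $k$. On $J\times J$ denote by $\phi_1,\phi_2$ the classes of the fibres of the two projections, and by $\gamma$ the class of the diagonal minus $\phi_1+\phi_2$. Then $\phi_1\phi_2=1$, $\gamma\phi_i=0$ and $\gamma^2=-2$. With $q=\kappa^2-4p$ we put
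\[
Q(z)=(2z-\kappa)(\phi_1+q\phi_2)+q\gamma \qquad\mbox{for } z\in\R .
\]
We have $Q(z)^2=2q\,((2z-\kappa)^2-q)$ and $Q(z)(\phi_1+\phi_2)=(2z-\kappa)(1+q)$. A class on an abelian surface is pseudoeffective if and only if its square and its degree are non-negative. Hence $Q(z)$ is pseudoeffective if and only if $2z-\kappa\ge\sqrt q$, that is, if and only if $z\ge u$.

On $Y=X\times J\times J$ consider the classes
\[
\Theta(z)=\mathrm{pr}_X^*\big(D(z\delta+\varepsilon)+mF\big)+\mathrm{pr}_{J\times J}^*\,Q(z).
\]
They depend affinely on $z$, and $\Theta(0)$ and $\Theta(\kappa)$ are integral. Note that $0<u<\kappa$. We claim that $\Theta(z)$ is pseudoeffective if and only if $z=u$.

For $z=u$ this follows from theorem \ref{t7}, i). Conversely, let $\Theta(z)$ be pseudoeffective. Restricting to the generic fibre of $Y\to X$ gives $z\ge u$. Next restrict to the generic fibre of $Y\to\PP^1\times J\times J$. On this surface $L$ is nef by lemma \ref{t8}. Hence
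\[
0\le(z\delta+\varepsilon)L=(z-u)\,\delta L ,
\]
and $z\le u$ by proposition \ref{t5}, ii). This proves the claim.

Let $\psi:Z\to Y$ be the projective bundle of rank one quotients of $\Oh(\Theta(0))\oplus\Oh(\Theta(\kappa))$, and let $\xi$ be the class of $\Oh_Z(1)$. For every divisor $A$ on $Y$ and every $i\ge1$ we have
\begin{equation}\label{eq:5}
H^0(Z,i\xi+\psi^*A)=\bigoplus_{j=0}^{i}H^0\big(Y,\,i\,\Theta(j\kappa/i)+A\big).
\end{equation}
Fix an ample divisor $A$ such that $\xi+\psi^*A$ is ample. For $l\ge2$ the class $\Theta(u)+A/l$ is big, hence so is $\Theta(z)+A/l$ for rational $z$ near $u$. By \eqref{eq:5} some multiple of $\xi+\psi^*A/l$ is effective. Therefore $\xi$ is pseudoeffective.

Now let $w$ be a closed point of $Z$ such that $\psi(w)$ lies on a curve $C=C_n\times\{b\}$ with $b\in J\times J$. Assume that $w\notin\Bm(\xi)$. The class $l\xi+\psi^*A$ is the sum of $(l-1)\xi$ and an ample class. Hence for each $l\ge2$ some multiple of it has a section which does not vanish at $w$. One of the components of this section in \eqref{eq:5} does not vanish at $\psi(w)$. So there is some $z_l\in[0,\kappa]$ such that $\Theta(z_l)+A/l$ is pseudoeffective and has non-negative degree on $C$.

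By the claim, every limit point of the $z_l$ equals $u$. We get $0\le\Theta(u)\cdot C=D\cdot C_n$, contradicting \eqref{eq:3}. Thus $\Bm(\xi)$ contains all closed points of $\psi^{-1}(C_n\times J\times J)$ for all $n$. It is therefore dense, and the theorem follows from lemma \ref{t9}.
\end{proof}

\end{document}
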